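\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmrk}[thm]{Remark}

\begin{document}

\title{Shifted convolution sums of newforms of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving in the shifted convolution sum of two holomorphic newforms of squarefree level $N$ as soon as its length exceeds $N^{1+\eps}$, uniformly in the shift. This is the range that the spectral method gives on the Lindel\"of hypothesis. The main step is to show that the $L^2$-mass of a newform cannot concentrate on any subset of the modular curve of relative measure $N^{-\eps}$.
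\end{abstract}

\maketitle

\section{Introduction}
\noindent Correlations of Hecke eigenvalues at nearby integers appear whenever one averages the square of an $L$-function of degree two. They make up the off-diagonal terms of moments, they underlie many subconvexity bounds, and they control how the mass of a modular form is distributed.

Write a holomorphic newform of weight $k$ as $f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e(nz)$ with $\lambda_f(1)=1$. The shifted convolution sum of two newforms is
\[
S(X,h)=\sum_{n\le X}\lambda_{f_1}(n+h)\overline{\lambda_{f_2}(n)},\qquad 1\le h\le X\,.
\]
The bound $|\lambda_f(n)|\le\tau(n)$ of Deligne \cite{De} and Deligne and Serre \cite{DS} gives $S(X,h)\ll X^{1+\eps}$, and the shifted convolution problem asks for a power saving. It goes back to Selberg \cite{Se}, and for fixed forms it has several solutions. Good \cite{Go} and Jutila \cite{Ju} used spectral theory, Duke, Friedlander and Iwaniec \cite{DFI} used the delta method, and Blomer and Harcos \cite{BH} found an exact spectral decomposition.

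\subsection{Uniformity in the level}
When the level $N$ grows with $X$, as it does in hybrid subconvexity problems \cite{HM}, the question becomes how short the sum may be in terms of $N$. The sieve method of Holowinsky \cite{Ho}, which Nelson \cite{Ne} adapted to the level aspect, applies to short sums, but it saves at most a power of the logarithm.

The range in which one can save a power is governed by the size of the functions
\[
F(z)=(\im z)^{k/2}|f(z)|
\]
on $Y=\Gamma_0(N)\backslash\HH$, which we equip with its hyperbolic probability measure $\mu$. A smoothed version of $S(X,h)$ is the $h$-th Fourier coefficient of $f_1\overline{f_2}$ along the closed horocycle of length $X$. For trivial characters and $(h,N)=1$, the Cauchy--Schwarz inequality and Weil's bound show that it is
\begin{equation}\label{eq:classical}
\ll X^{1+\eps}\,\|F_1\|_4\|F_2\|_4\Big(\frac NX+\frac1{X^{1/2}}\Big)^{1/2}\,.
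\end{equation}
By Watson's formula \cite{Wat}, the Lindel\"of hypothesis for triple product $L$-functions implies $\|F\|_4\ll N^\eps$, and hence a power saving for $X\ge N^{1+\eps}$. Such a bound for the $L^4$-norm is not known for an individual form; see Blomer \cite{Bl} and Buttcane and Khan \cite{BK}. For squarefree $N$, the sup-norm bound of Khayutin, Nelson and Steiner \cite{KNS} gives $\|F\|_4^4\ll N^{1/2+\eps}$, and hence a power saving for $X\ge N^{3/2+\eps}$. We know of no wider range for general forms and shifts, even when $f_1=f_2$ and $h=1$.

Our main result establishes the range $X\ge N^{1+\eps}$ unconditionally.

\begin{thm}\label{thm:A}
Let $\eps>0$ and $k_1,k_2\ge1$. There is $\delta>0$ with the following property. Let $N$ be squarefree, and let $f_1,f_2$ be holomorphic newforms of weights $k_1,k_2$, of levels dividing $N$ and with arbitrary characters. Then for $X\ge N^{1+\eps}$ and $1\le h\le X$
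\[
\sum_{n\le X}\lambda_{f_1}(n+h)\overline{\lambda_{f_2}(n)}\ll X^{1-\delta}\,.
\]
The implied constant depends only on $\eps$, $k_1$ and $k_2$.
\end{thm}

For $X<N$ the horocycle is shorter than the area of $Y$, and \eqref{eq:classical} is trivial even on the Lindel\"of hypothesis. Just beyond this length we obtain equidistribution of mass.

\begin{cor}\label{cor:horo}
Let $\eps>0$ and $k\ge1$. There is $\delta>0$ such that for every newform of weight $k$ and squarefree level $N$, every $0<y\le N^{-1-\eps}$ and every interval $J\subseteq[0,1]$
\[
\int_J F(x+iy)^2\,dx=|J|\int_0^1F(x+iy)^2\,dx+O_{\eps,k}(y^\delta)\,.
\]
\end{cor}

\subsection{Concentration of mass}
We do not improve the bound for $\|F\|_4$. Instead we show that the large values of $F$ can be discarded.

\begin{thm}\label{thm:B}
Let $\eps>0$ and $k\ge1$. There is $\delta>0$ such that every newform of weight $k$, squarefree level $N$ and arbitrary character satisfies
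\[
\int_{\{F\ge N^\eps\}}F^2\,d\mu\ll_{\eps,k}N^{-\delta}\,.
\]
\end{thm}

In particular, the mass of $F^2$ on any set of measure $N^{-\eps}$ is at most a negative power of $N$. Bourgain and Lindenstrauss \cite{BoL} and Brooks and Lindenstrauss \cite{BrL} used the eigenvalue equation to exclude concentration on sets which have little overlap with their Hecke translates. For an arbitrary set of measure $N^{-\eps}$ we have no such information, and even the Ramanujan conjecture allows just enough overlap to carry an eigenfunction. Neighbourhoods of a cusp do have this much overlap. We show that any set with the same property must come close to a cusp, where $F$ has little mass.

\begin{rmrk}
Theorem \ref{thm:B} is proved by contradiction, and we obtain no numerical value for $\delta$. We use that $N$ is squarefree to describe the cusps and the Eisenstein series, and to exclude quadratic twists. We do not treat other levels.
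\end{rmrk}

\subsection{Outline of the paper}
Section \ref{sec:spec} collects the spectral background. Its main consequence is that very few Maass newforms, of all levels up to $N^2$ together, have Hecke eigenvalues biased in one direction at the primes of size $P=N^s$. In Section \ref{sec:ground} we bound the number of Hecke edges between two small sets, and we call the sets linked if the bound is attained.

Sections \ref{sec:cubes} and \ref{sec:climb} contain the proof of Theorem \ref{thm:B}. Proposition \ref{prop:cubes} lifts a linked pair to the curves of level $Nqq'$, for primes $q,q'$ of size $P$. The lifts correlate with biased forms, and for most $q,q'$ every such form comes from level $N$. In Proposition \ref{prop:climb} we deduce that one Hecke step away there is another linked set, smaller by a factor $P$. Repeating this step leads to a contradiction unless we started near a cusp. Finally, in Section \ref{sec:sum} we truncate $F_1$ and derive Theorem \ref{thm:A} from Weil's bound.

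The repeated completion of squares indexed by two primes resembles the pyramids of Walsh \cite{Wal} in the Fourier uniformity problem. Counting configurations by the entropy of a Markov chain is a standard device in work on Sidorenko's conjecture \cite{Sz}.

\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$, and $\tau(n)$ is the divisor function. On every quotient of $\HH$ the hyperbolic probability measure is called $\mu$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$. The set of points at distance less than $1$ from a set $B$ is $B^+$. Implied constants may depend on the weights and on fixed parameters.

In Sections \ref{sec:spec}--\ref{sec:climb} the level $N$ runs through a sequence of squarefree integers tending to infinity, and all sets and functions may depend on $N$. We write $A\lesssim B$ for $A\le N^{o(1)}B$.

\section{Spectral theory and Hecke eigenvalues}\label{sec:spec}
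Fix $0<s\le1/20$ and put $P=N^s$. Let $\mP$ be the set of primes in $[P,2P]$ not dividing $N$, so that $|\mP|\gtrsim P$. We use the averages
\[
\EE_p=\frac1{|\mP|}\sum_{p\in\mP},\qquad \EE_m=\frac1{|\mP|^2}\sum_{q\ne q'\in\mP}\quad\text{with } m=qq'\,.
\]

\subsection{Basic spectral theory}
For squarefree $m$ coprime to $N$ let $Y_m=\Gamma_0(Nm)\backslash\HH$, so that $Y=Y_1$. If $dm'\mid m$, then $z\mapsto dz$ is a measure-preserving map $Y_m\to Y_{m'}$. For $(n,Nm)=1$ the Hecke operators
\[
T_na(z)=n^{-1/2}\sum_{n_1n_2=n}\ \sum_{j\bmod n_2}a\Big(\frac{n_1z+j}{n_2}\Big)
\]
on $L^2(Y_m)$ are self-adjoint and commute, and $T_{p^2}=T_p^2-1$. We call the $p+1$ points occurring in $T_pa(z)$ the $p$-neighbours of $z$. This is a symmetric relation, and a neighbour will mean a $p$-neighbour for some $p\in\mP$. Put
\[
M_p=\frac{\sqrt p}{p+1}T_p,\qquad M_n=\prod_{p\mid n}M_p,\qquad \mM=\EE_pM_p\,,
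\]
where on $Y_m$ the terms with $p\mid m$ are omitted from $\EE_p$. For real $a,b\in L^2(Y_m)$ and squarefree $n$ coprime to $Nm$,
\begin{equation}\label{eq:unfold}
\langle a,M_nb\rangle=\int_{Y_{mn}}a(z)b(nz)\,d\mu\,.
\end{equation}

The space $L^2(Y_m)$ splits into the constants, the Eisenstein spectrum and the cusp forms \cite{Iw}. As $Nm$ is squarefree, the Eisenstein spectrum is generated by the series $E(dz,1/2+it)$ with $d\mid Nm$, where $E$ has level one, and $T_p$ acts on them by $2\cos(t\log p)$. The cusp forms split into the oldclasses of Maass newforms $u$ with trivial character and level dividing $Nm$. On such a class the spectral parameter is $t_u$ and $T_p$ acts by a real number $\lambda_u(p)$. By Kim and Sarnak \cite{Ki}, $|\lambda_u(p)|\le2p^{7/64}$. For $R\ge1$, the part of a function $a$ with spectral parameter $|t|>R$ has norm at most $\|\nabla a\|/R$.

Let $m=qq'$ with distinct $q,q'\in\mP$. Denote by $O_m\subset L^2(Y_m)$ the space of sums $v(z)=\sum_{d\mid m}a_d(dz)$ with $a_d\in L^2(Y)$ of mean zero. It is stable under $\mM$ and under the spectral projections of the Laplacian. By \eqref{eq:unfold} and the Kim--Sarnak bound the four summands are almost orthogonal, so $\|v\|^2\ge\frac12\sum_d\|a_d\|^2$. Hence $O_m$ is closed, and
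\begin{equation}\label{eq:old}
\|\operatorname{proj}_{O_m}a\|\ll\max_{d\mid m}\|\Pi_da\|\,,
\end{equation}
where $\Pi_da\in L^2(Y)$ is the average of $a$ over the fibres of $z\mapsto dz$. The orthogonal complement of $\CC\oplus O_m$ is spanned by the oldclasses of newforms whose level is divisible by $q$ or $q'$.

\subsection{Hecke eigenvalues at small primes}
We use the automorphic large sieve in the following form. It is \cite[Theorem 1.1]{TZ}, combined with the polynomial bound for the number of representations of bounded conductor.

\begin{thm}[Thorner and Zaman \cite{TZ}]\label{thm:LS}
There is an absolute constant $A$ such that for $\nu\in\{2,3\}$, $Q\ge2$, $x\ge Q^A$ and any complex numbers $\alpha_n$
\[
\sum_\pi\Big|\sum_{n\le x}\alpha_n\lambda_\pi(n)\Big|^2\ll_\eps x^{1+\eps}\sum_{n\le x}|\alpha_n|^2\,,
\]
where $\pi$ runs over the cuspidal automorphic representations of $\mathrm{PGL}_\nu$ over $\mathbb Q$ of analytic conductor at most $Q$.
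\end{thm}

The first part of the next lemma follows an argument of Iwaniec \cite{Iw2}. The second is Linnik's method as used by Duke and Kowalski \cite{DK}.

\begin{lem}\label{lem:primes}
Let $\mathcal U$ be the set of Maass newforms with trivial character, squarefree level at most $N^2$ and $|t_u|\le N$. Let $r\in\{1,2\}$.
\begin{enumerate}
\item[(i)] Uniformly for $u\in\mathcal U$ we have $\EE_p|\lambda_u(p^r)|^2\lesssim1$.
\item[(ii)] There is an absolute constant $A_1\ge1$ such that, uniformly for $|c_p|\le1$ and $0<c\le1/4$, the number of $u\in\mathcal U$ with $|\EE_p\,c_p\lambda_u(p^r)|\ge P^{-c}$ is $\lesssim N^{A_1c}$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\pi=u$ if $r=1$ and $\pi=\sym^2u$ if $r=2$, so that $\lambda_\pi(p)=\lambda_u(p^r)\ll p^{7/32}$. A non-trivial quadratic twist of $u$ does not have squarefree level. Therefore $\sym^2u$ is cuspidal \cite{GJ} and determines $u$ \cite{Ra}. All these $\pi$ have conductor at most $Q=N^{O(1)}$. Let $j$ be the least integer with $P^j\ge Q^A$ and let $x=(2P)^j$. Then $j$ is bounded, and $P^{2j}\le N^{A_1}$ with $A_1$ absolute.

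Theorem \ref{thm:LS} with $\alpha_n=\overline{\lambda_\pi(n)}$ gives $\sum_{n\le x}|\lambda_\pi(n)|^2\lesssim P^j$. Suppose that $\sigma=\sum_{p\in\mP}|\lambda_\pi(p)|^2$ exceeds $P$. Then the products of $j$ distinct primes from $\mP$ contribute at least $(\sigma-O(P^{1/2}))^j/j!$ to this sum. Thus $\sigma\lesssim P$, which is (i).

For (ii), let $\alpha_n=c_{p_1}\cdots c_{p_j}$ if $n$ is a product of distinct primes $p_1,\dots,p_j\in\mP$, and let $\alpha_n=0$ otherwise. Then $\sum_n\alpha_n\lambda_\pi(n)$ is the $j$-th elementary symmetric function of the numbers $c_p\lambda_\pi(p)$. For a form counted in (ii) their sum has modulus $\gtrsim P^{1-c}$, while by (i) their $l$-th power sum is $\lesssim P^{l/2}$ for $l\ge2$. By Newton's identities $|\sum_n\alpha_n\lambda_\pi(n)|\gtrsim P^{(1-c)j}$. Theorem \ref{thm:LS} now shows that there are $\lesssim P^{2cj}$ such forms.
\end{proof}

\subsection{Technical lemmas}
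The Atkin--Lehner involutions are isometries of $Y$ that commute with $T_p$ for $p\nmid N$ and permute the cusps transitively. For $z\in Y$ let $\hgt(z)$ be the largest imaginary part of a point of $\HH$ lying over $z$ or over one of its images under these involutions.

\begin{lem}\label{lem:height}
We have $\hgt(z)\gg1/N$. The height changes by a factor at most $p$ between $p$-neighbours, and by a bounded factor within distance $1$. Moreover,
\begin{equation}\label{eq:ball}
\mu(\{z\}^+)\gtrsim N^{-1}(1+\hgt(z))^{-1}\,.
\end{equation}
For a newform of level $N$ we have $F\ll N$ and $\|F\|\lesssim1$, and
\begin{equation}\label{eq:cuspmass}
\int_{\{\hgt\ge1/x\}}F^2\,d\mu\lesssim\frac xN\qquad(1\le x\ll N)\,.
\end{equation}
\end{lem}
\begin{proof}
Write $z=\gamma z_0$ with $\gamma\in\mathrm{SL}_2(\ZZ)$ and $z_0$ in the standard fundamental domain, and let $w\le N$ be the width of the cusp $\gamma\infty$. Then $\hgt(z)\ge\im z_0/w\gg1/N$, and $O(1+\im z_0/w)$ elements of $\Gamma_0(N)$ move $z$ by at most $2$. Since $Y$ has area $N^{1+o(1)}$, this gives \eqref{eq:ball}. Each of the points $pz$ and $(z+j)/p$ has imaginary part at least $\im z/p$, and $\log\im z$ is $1$-Lipschitz, which gives the claims about the variation of the height.

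An Atkin--Lehner involution takes $F$ to the function attached to another newform of level $N$ \cite{AL}. The Fourier expansion therefore gives $F\ll N$, and it bounds the integral in \eqref{eq:cuspmass} by
\[
\ll\frac{\tau(N)}N\int_{1/x}^\infty\sum_{n\ge1}\tau(n)^2n^{k-1}e^{-4\pi ny}y^{k-2}\,dy\lesssim\frac xN\,.
\]
Taking for $x$ a suitable multiple of $N$ gives $\|F\|\lesssim1$.
\end{proof}

We also need two local facts. Let $a^*(z)$ be the supremum of $|a|$ over $\{z\}^+$. Apply Cauchy's estimates and the Sobolev inequality on balls of radius $2$ in $\HH$, and integrate over the centre. This gives
\begin{equation}\label{eq:local}
\|F^*\|+\|\nabla F\|\ll\|F\|,\qquad\|a^*\|\ll R^2\|a\|
\end{equation}
whenever $a$ has spectral support in $|t|\le R$ with $R\ge1$. Secondly, $\mu(B^{++})\ll\mu(B^+)$ for every set $B$. Indeed, after lifting to $\HH$, the ball of radius $3$ about any point of $B^{++}$ contains a unit ball inside $B^+$, and we may again integrate over the centre.

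\section{Groundwork}\label{sec:ground}
\subsection{Hecke edges between small sets}
Call a set $B$ \emph{thin} if $\mu(B^+)\le P^{-2}$.

\begin{lem}\label{lem:thin}
Let $n$ be $1$ or a product of at most two distinct primes from $\mP$, and let $a\in L^2(Y_n)$ be supported on a thin set. Then, uniformly in $n$ and $a$,
\[
\|\mM a\|^2\le\EE_p\|M_pa\|^2\lesssim P^{-1}\|a\|^2\,.
\]
If $n=1$, then also $\EE_m\|M_ma\|^2\lesssim P^{-2}\|a\|^2$.
\end{lem}
\begin{proof}
We first remove the high frequencies by a majorisation argument. Fix a smooth function $\psi(z,w)\ge0$ depending only on $\dist(z,w)$, supported where the distance is less than $1$, and of norm one in $L^2(\HH)$ as a function of $w$. Put $\tilde a(z)=\|\psi(z,\cdot)a\|_{L^2(\HH)}$. Then $\|\tilde a\|=\|a\|$ and $\|\nabla\tilde a\|\ll\|a\|$. Each $M_l$ is an average of compositions with isometries, so Minkowski's inequality gives $\widetilde{M_la}\le M_l\tilde a$ pointwise. In particular $\|M_la\|\le\|M_l\tilde a\|$.

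The support of $\tilde a$ has measure at most $P^{-2}$, so its constant component has norm at most $\|a\|/P$. Its component with $|t|>N$ has norm $O(\|a\|/N)$. On these two components we use $\|M_l\|\le1$, and on the rest of the spectrum we use Lemma \ref{lem:primes}(i) and the bound $2$ for the Eisenstein eigenvalues.
\end{proof}

For $B_0,B_1\subset Y$ we always write $\beta_j=\mu(B_j^+)$. We say that $(B_0,B_1)$ is \emph{linked} if
\begin{equation}\label{eq:linked}
N^{-O(1)}\le\beta_0,\beta_1\le P^{-5}\qquad\text{and}\qquad\langle\II_{B_0},\mM\II_{B_1}\rangle\gtrsim P^{-1/2}(\beta_0\beta_1)^{1/2}\,.
\end{equation}
By Lemma \ref{lem:thin} the inner product cannot be larger. The $p$-neighbours of a set $B$ have measure at most $(p+1)\mu(B)$, and taking neighbours commutes with $B\mapsto B^+$. Hence for a linked pair the sets $B_j^+$ are thin, and so is the union of $B_0$, $B_1$ and all their neighbours.

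\subsection{Random paths}
An \emph{edge} is a pair $(p,z)$ with $p\in\mP$ and $z\in Y_p$. It has label $p$ and leads from $z\in Y$ to $pz\in Y$, and the Atkin--Lehner involution at $p$ reverses it. We give the set of edges the probability measure for which $p$ is uniform and $z$ has law $\mu$. A \emph{path} is a sequence of consecutive edges, and the paths of length $n$ carry the law of the stationary random walk.

If the labels $p_1,\dots,p_n$ are distinct, then up to a null set a path is the same as a point $z\in Y_{p_1\cdots p_n}$ with law $\mu$, its vertices being $z,p_1z,p_1p_2z,\dots$. Thus permuting distinct labels while keeping $z$ fixed preserves both the measure and the endpoints.

Let $Z$ be a random path, a random vertex, or a random pair of a label and a vertex. If $Z$ has density $\rho$ with respect to the reference measure, its relative entropy is $D(Z)=\EE\log\rho(Z)\ge0$. We use the following standard properties \cite{CT}.
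\begin{enumerate}
\item[(a)] Passing to a part of $Z$ does not increase $D$. If $Z$ takes values in a set of measure $\beta$, then $D(Z)\ge\log(1/\beta)$, and the same holds conditionally on a part of $Z$.
\item[(b)] For $\Phi\ge0$, Jensen's inequality gives $\EE\log\Phi(Z)-D(Z)\le\log\int\Phi$.
\item[(c)] If a path $L$ is cut at a vertex $v$ into $L_1$ and $L_2$, then $D(L)\ge D(L_1)+D(L_2)-D(v)$. Equality holds if $L_1$ and $L_2$ are independent given $v$.
\item[(d)] After conditioning on an event of probability $\varpi$, the relative entropy of $Z$ is at most $(D(Z)+\log2)/\varpi$.
\end{enumerate}
For a random path $L$ of length $n$ from $x$ to $y$ define its \emph{defect}
\[
\Delta(L)=D(L)-\tfrac12\big(D(x)+D(y)+n\log P\big)\,.
\]
Property (c) says that $\Delta(L)\ge\Delta(L_1)+\Delta(L_2)$.

\begin{lem}\label{lem:entropy}
Let $\mathbf e$ be a random edge from $x$ to $y$ with label $p$ and $D(\mathbf e)<\infty$. If $y$ takes values in a thin set, then
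\[
D(\mathbf e)\ge\tfrac12\big(D(p,x)+D(y)+\log P\big)-o(\log N)\,.
\]
In particular $\Delta(\mathbf e)\ge-o(\log N)$.
\end{lem}
\begin{proof}
Let $\rho_0$ and $\rho_1$ be the densities of $(p,x)$ and $y$, and apply (b) with $\Phi=\sqrt{\rho_0(p,x)\rho_1(y)}$. By Cauchy--Schwarz and Lemma \ref{lem:thin},
\[
\int\Phi=\EE_p\big\langle\sqrt{\rho_0(p,\cdot)},M_p\sqrt{\rho_1}\big\rangle\lesssim P^{-1/2}\,.\qedhere
\]
\end{proof}

\section{Lifting a linked pair}\label{sec:cubes}
For $m=qq'$ and $j=0,1$ put
\[
E_j(m)=\{z\in Y_m:\ z,mz\in B_j\},\qquad E_j'(m)=\{z\in Y_m:\ z,mz\in B_j^+\}\,.
\]
By \eqref{eq:unfold}, $\mu(E_j'(m))\le\beta_j^{1/2}\|M_m\II_{B_j^+}\|$. So for a linked pair Lemma \ref{lem:thin} gives
\begin{equation}\label{eq:Esize}
\EE_m\,\mu(E_j(m))^2\le\EE_m\,\mu(E_j'(m))^2\lesssim(\beta_j/P)^2\,.
\end{equation}
We now show that, on average over $m$, the sets $E_0(m)$ and $E_1(m)$ are again joined by as many edges as \eqref{eq:Esize} and Lemma \ref{lem:thin} allow.

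\begin{prop}[Lifting]\label{prop:cubes}
If $(B_0,B_1)$ is linked, then
\[
\EE_m\langle\II_{E_0(m)},\mM\II_{E_1(m)}\rangle\gtrsim P^{-3/2}(\beta_0\beta_1)^{1/2}\,.
\]
\end{prop}
\begin{proof}
Put $b_j=\log(1/\beta_j)$, and abbreviate $o(\log N)$ to $o$. Let $\mathbf e$ be uniformly distributed on the edges from $B_0$ to $B_1$, with label $p$ and endpoints $x,y$. By \eqref{eq:linked} we have $D(\mathbf e)\le\frac12(b_0+b_1+\log P)+o$. By (a) we have $D(p,x)\ge D(x)\ge b_0$ and $D(p,y)\ge D(y)\ge b_1$. Lemma \ref{lem:entropy}, applied to $\mathbf e$ and to its reverse, shows that all of these are equalities up to $o$. In particular $\Delta(\mathbf e)=o$. Moreover $D(p,x)-D(x)=o$, so by Fano's inequality the largest conditional probability of a label given $x$ has expectation $o(1)$. The same holds given $y$.

Fix an even integer $n$. Let $L$ be the Markov path
\[
y_0,\ x_0,\ x_1,\ \dots,\ x_n
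\]
whose edges are alternately distributed as the reverse of $\mathbf e$ and as $\mathbf e$. Thus $y_0\in B_1$ and $x_i\in B_{i\bmod2}$, and $\Delta(L)=o$ by (c). By the previous paragraph the labels $q,p_1,\dots,p_n$ of $L$ are distinct with probability $1-o(1)$, and we condition on this event. By (a) and (d) we still have
\[
\Delta(L)\le o,\qquad D(y_0)=b_1+o,\qquad D(x_i)=b_{i\bmod2}+o\,.
\]

Now $L$ corresponds to a point $z\in Y_{qp_1\cdots p_n}$, and $x_i=qp_1\cdots p_iz$. Put $y_i=p_1\cdots p_iz$. It is a neighbour of $x_i$, so all $x_i$ and $y_i$ lie in one thin set. For $0\le i<n$, moving the label $q$ turns $L$ into the path
\[
y_0,\ \dots,\ y_i,\ y_{i+1},\ x_{i+1},\ \dots,\ x_n\,,
\]
which has the same defect. Let $R_i$ be its edge from $y_i$ to $y_{i+1}$, and let $Q_i$ be its subpath $y_i,y_{i+1},x_{i+1}$. Every edge has defect at least $-o$ by Lemma \ref{lem:entropy}, so $\Delta(R_i)\ge-o$, and $\Delta(Q_i)\le o$ by (c). Consequently
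\[
2D(Q_i)-D(R_i)\le\tfrac12\big(D(y_i)-D(y_{i+1})\big)+D(x_{i+1})+\tfrac32\log P+o\,.
\]
The first term telescopes when we average over $i$. Hence for some $i$
\begin{equation}\label{eq:flat}
2D(Q_i)-D(R_i)\le\frac{b_1}{2n}+\frac{b_0+b_1+3\log P}2+o\,.
\end{equation}

Let $A_p=\{w\in Y_p:\ w\in B_0,\ pw\in B_1\}$, and define a function on edges by $\Theta(p,w)=\mM\II_{A_p}(w)$. Suppose that $i$ is even, so that $x_i\in B_0$ and $x_{i+1}\in B_1$. Given $R_i$, the second edge of $Q_i$ then lies in a set of conditional measure $\Theta(R_i)$. So $D(Q_i)-D(R_i)\ge-\EE\log\Theta(R_i)$ by (a), and (b) with $\Phi=\Theta^2$ gives
\[
\log\EE_p\|\mM\II_{A_p}\|^2\ge2\,\EE\log\Theta(R_i)-D(R_i)\ge D(R_i)-2D(Q_i)\,.
\]
If $i$ is odd, the same holds with $B_0$ and $B_1$ interchanged. This does not change the left-hand side, because reversing edges commutes with $\mM$. As $n$ is arbitrary and $b_1\ll\log N$, it follows from \eqref{eq:flat} that
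\begin{equation}\label{eq:square}
\EE_p\|\mM\II_{A_p}\|^2\gtrsim P^{-3/2}(\beta_0\beta_1)^{1/2}\,.
\end{equation}

Expand the square as an average of $\langle M_q\II_{A_p},M_{q'}\II_{A_p}\rangle$ over $q,q'\neq p$. Since $A_p$ is thin, two applications of Lemma \ref{lem:thin} show that the terms $q=q'$ contribute
\[
\lesssim P^{-2}\,\EE_p\,\mu(A_p)\lesssim P^{-5/2}(\beta_0\beta_1)^{1/2}
\]
to \eqref{eq:square}, which is negligible. If $q\ne q'$ and $m=qq'$, then by \eqref{eq:unfold} the term equals
\[
\mu\{z\in Y_{pm}:\ z,mz\in B_0,\ \ pz,pmz\in B_1\}=\langle\II_{E_0(m)},M_p\II_{E_1(m)}\rangle\,.
\]
Averaging over $p$ and $m$ completes the proof.
\end{proof}

\section{Large values of newforms}\label{sec:climb}
\subsection{Passing to a smaller set}

\begin{prop}[Shrinking]\label{prop:climb}
Let $(B_0,B_1)$ be linked. Then there is a set $B_2$, consisting of neighbours of points of $B_0$, such that $(B_2,B_0)$ is linked and $\mu(B_2^+)\lesssim\beta_0/P$.
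\end{prop}
\begin{proof}
Put $c=s/(4A_1)$ and $c_p=\sqrt{Pp}/(p+1)$. Call $q\in\mP$ \emph{bad} if it divides the level of some $u\in\mathcal U$ with $|\EE_p\,c_p\lambda_u(p)|\ge P^{-c}$. Each level has $O(1)$ prime factors in $\mP$, so by Lemma \ref{lem:primes}(ii) there are at most $P^{1/2}$ bad primes. Call $m=qq'$ \emph{good} if neither $q$ nor $q'$ is bad. For good $m$, the operator $\mM$ has norm $O(P^{-1/2-c})$ on the part of $(\CC\oplus O_m)^\perp$ with $|t|\le N$. Here the two omitted primes $p\mid m$ are negligible.

Fix $0<\kappa<s/10$. Let $G(m)$ be the set of $z\in E_0(m)$ such that
\[
\big(\Pi_d\II_{E_0(m)}\big)(dz)\ge N^{-\kappa}\quad\text{for some }d\mid m\,.
\]
We claim that
\begin{equation}\label{eq:claim}
\EE_m\,\mu(G(m))\gtrsim\beta_0/P\,.
\end{equation}

For arbitrary subsets $H(m)\subseteq E_0(m)$, Lemma \ref{lem:thin} and \eqref{eq:Esize} give
\begin{equation}\label{eq:subset}
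\EE_m\langle\II_{H(m)},\mM\II_{E_1(m)}\rangle\lesssim P^{-1}\beta_1^{1/2}\big(\EE_m\,\mu(H(m))\big)^{1/2}\,.
\end{equation}
By \eqref{eq:Esize} and Cauchy--Schwarz, those $m$ which are not good contribute $\lesssim P^{-5/4}\beta_0$ to $\EE_m\,\mu(E_0(m))$. By \eqref{eq:subset} they are negligible in Proposition \ref{prop:cubes}.

Let $m$ be good, and let $a$ be the indicator function of $E_0(m)\setminus G(m)$. Then $\Pi_da\le N^{-\kappa}$ everywhere, so $\|\Pi_da\|^2\le N^{-\kappa}\|a\|^2$ for each $d\mid m$. Let $w=\max(0,1-\dist(\cdot,B_1))$ and $b(z)=w(z)w(mz)$. Then $b\ge\II_{E_1(m)}$, and $\|b\|^2+\|\nabla b\|^2\ll\mu(E_1'(m))$. We split $\langle a,\mM b\rangle$ into four spectral parts. Relative to $\mu(E_0(m))^{1/2}\mu(E_1'(m))^{1/2}$,
\begin{itemize}
\item the constants contribute at most $(\beta_0\beta_1)^{1/2}\le P^{-5}$;
\item the spectrum with $|t|>N$ contributes $O(1/N)$;
\item the rest of $O_m$ contributes $\lesssim P^{-1/2}N^{-\kappa/2}$, by \eqref{eq:old} and Lemma \ref{lem:primes}(i);
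\item the rest of $(\CC\oplus O_m)^\perp$ contributes $O(P^{-1/2-c})$.
\end{itemize}
On averaging over $m$ and using \eqref{eq:Esize}, we see that the sets $E_0(m)\setminus G(m)$ contribute
\[
\lesssim(N^{-\kappa/2}+P^{-c})P^{-3/2}(\beta_0\beta_1)^{1/2}
\]
in Proposition \ref{prop:cubes}. The lower bound there therefore holds with $G(m)$ in place of $E_0(m)$, and \eqref{eq:claim} follows from \eqref{eq:subset}.

Next we make $G(m)$ explicit. We have
\[
\Pi_d\II_{E_0(m)}=\begin{cases}\II_{B_0}\cdot M_m\II_{B_0},&\text{if }d\in\{1,m\}\,;\\ M_q\II_{B_0}\cdot M_{q'}\II_{B_0},&\text{if }d\in\{q,q'\}\,.\end{cases}
\]
By Chebyshev's inequality and Lemma \ref{lem:thin}, the divisors $d=1$ and $d=m$ contribute $\lesssim N^{2\kappa}\beta_0/P^2$ to \eqref{eq:claim}, which is negligible. For $z\in Y$ let $\vartheta(z)$ be the proportion of $q\in\mP$ with $M_q\II_{B_0}(z)\ge N^{-\kappa}$. The other two divisors contribute at most $2\int\vartheta^2d\mu$. Together with another application of Lemma \ref{lem:thin}, this gives
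\[
\int_Y\vartheta^2\,d\mu\gtrsim\frac{\beta_0}P,\qquad\int_Y\vartheta\,d\mu\lesssim N^{2\kappa}\frac{\beta_0}P\,.
\]
Hence $B_2=\{\vartheta\ge N^{-3\kappa}\}$ has measure $\gtrsim\beta_0/P$.

On $B_2$ we have $\mM\II_{B_0}\ge N^{-4\kappa}$. In particular each point of $B_2$ has a neighbour in $B_0$, and $\mM\II_{B_0^+}\ge N^{-4\kappa}$ on $B_2^+$. Using Lemma \ref{lem:thin} once more, we obtain
\[
\mu(B_2^+)\lesssim N^{8\kappa}\frac{\beta_0}P,\qquad\langle\II_{B_2},\mM\II_{B_0}\rangle\gtrsim N^{-4\kappa}\frac{\beta_0}P\,.
\]
This holds for every small fixed $\kappa$, so we may let $\kappa$ tend to zero sufficiently slowly as $N\to\infty$. The resulting set $B_2$ has all the required properties.
\end{proof}

\subsection{Finding a linked pair}
From now on $0<\eps<1$ and $s=\eps/20$.

\begin{lem}\label{lem:start}
Suppose that a sequence of newforms of weight $k$ and level $N$ satisfies $\int_{\{F\ge N^\eps\}}F^2d\mu\gtrsim1$. Then there is a linked pair $(B_0,B_1)$ with
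\[
\beta_0\lesssim P^3N^{-2\eps}\qquad\text{and}\qquad\hgt\ll P^2N^{\eps/2-1}\ \text{ on }B_0\,.
\]
\end{lem}
\begin{proof}
Let $B=\{F\ge N^\eps,\ \hgt\le N^{\eps/2-1}\}$. By \eqref{eq:cuspmass} and \eqref{eq:local} we have $\int_BF^2d\mu\gtrsim1$ and $\mu(B^+)\lesssim N^{-2\eps}$. Let $C$ be the set of points reached from $B$ by at most two steps with the same label. Then $\mu(C^+)\lesssim P^3N^{-2\eps}$, and $\hgt\ll P^2N^{\eps/2-1}$ on $C^+$. Put $a=F\cdot\max(0,1-\dist(\cdot,C))$, so that $\|a\|+\|\nabla a\|\lesssim1$. We first find a function $v$ on $Y$ with
\begin{equation}\label{eq:v}
\|v^*\|\lesssim1,\qquad\langle a,\mM|v|\rangle\gtrsim P^{-1/2}\,.
\end{equation}

Taking absolute values in the eigenvalue equation for $f$ gives $T_nF\ge|\lambda_f(n)|F$ for $(n,N)=1$. Hence for $r=1,2$
\begin{equation}\label{eq:subharm}
\langle a,T_{p^r}a\rangle\ge\langle F\II_B,T_{p^r}F\rangle\ge|\lambda_f(p^r)|\int_BF^2\,d\mu\,.
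\end{equation}
If $|\lambda_f(p)|\ge1/2$ for at least half of the $p\in\mP$, then $v=F$ satisfies \eqref{eq:v}.

Otherwise let $c_p$ be the indicator function of the primes with $|\lambda_f(p)|<1/2$. For these primes $|\lambda_f(p^2)|\ge3/4$ by the Hecke relation. So by \eqref{eq:subharm} the function
\[
\Lambda=\EE_p\,c_p(\lambda(p)^2-1)
\]
on the spectrum of $Y$ has integral $\gtrsim1$ against the spectral measure of $a$. Here $\lambda(p)$ denotes the eigenvalue of $T_p$. Since $\Lambda\ll P$, the constants contribute $\lesssim P\mu(C^+)$ and the spectrum with $|t|>N$ contributes $\lesssim P/N^2$, and both are negligible. On the rest of the spectrum $|\Lambda|\lesssim1$ by Lemma \ref{lem:primes}(i). As $\|\nabla a\|\lesssim1$, there is $R=N^{o(1)}$ such that the non-constant part of the spectrum with $|t|\le R$ and $\Lambda\ge1/R$ has spectral measure $\gtrsim1$.

By Lemma \ref{lem:primes}(ii) with $r=2$, this part is covered by $N^{o(1)}$ oldclasses and by $N^{o(1)}$ intervals of Eisenstein spectrum of length $1/(10\log2P)$, each of which meets it. Let $v$ be the projection of $a$ to one of these pieces, chosen so that $\|v\|\gtrsim1$. Then $\|v^*\|\lesssim1$ by \eqref{eq:local}. At some point of the piece $\Lambda>0$, and there $\EE_p\lambda(p)^2\ge\EE_p\,c_p\ge1/2$.

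For an oldclass we also have $\EE_p\lambda(p)^4\lesssim1$ by Lemma \ref{lem:primes}(i), so $\EE_p|\lambda(p)|\gtrsim1$ by H\"older's inequality. For an interval we have $|\lambda(p)|\le2$, so a positive proportion of $p$ satisfy $|\lambda(p)|\ge1/2$ at that point, and $\lambda(p)$ varies by at most $1/5$ on the interval. In both cases
\[
\EE_p\langle a,T_p|v|\rangle\ge\EE_p|\langle a,T_pv\rangle|=\EE_p|\langle v,T_pv\rangle|\gtrsim1\,,
\]
which proves \eqref{eq:v}.

Now decompose \eqref{eq:v} dyadically according to the sizes of $F$ and $|v|$. Values below $1/N$ are negligible. For the other ranges put
\[
B_0=\{z\in C^+:\ V_0\le F(z)<2V_0\}\,,
\]
and let $B_1$ be the set of neighbours $z$ of points of $C^+$ with $V_1\le|v(z)|<2V_1$. The bounds for $F^*$ and $v^*$ give $\beta_j\lesssim V_j^{-2}$. If $B_j$ is not empty, then $\beta_j\ge N^{-O(1)}$ by \eqref{eq:ball}, so only $O(\log^2N)$ pairs $(V_0,V_1)$ occur. For one of them
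\[
\langle\II_{B_0},\mM\II_{B_1}\rangle\gtrsim P^{-1/2}(V_0V_1)^{-1}\gtrsim P^{-1/2}(\beta_0\beta_1)^{1/2}\,.
\]
Finally $\beta_0\ll\mu(C^+)$ and $\beta_1\ll P^2\mu(C^+)$. Both are at most $P^{-5}$, since $N^{2\eps}=P^{40}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume $\eps<1$. If no $\delta$ works, there is a sequence of newforms with $N\to\infty$ as in Lemma \ref{lem:start}. Apply Proposition \ref{prop:climb} to the resulting pair $j=\lceil1/s\rceil$ times in succession. By Lemma \ref{lem:height} we arrive at a non-empty set $B$ with
\[
\mu(B^+)\lesssim P^{3-j}N^{-2\eps}\qquad\text{and}\qquad\hgt\ll P^{2+j}N^{\eps/2-1}\ \text{ on }B\,.
\]
Since $P^j\ge N$, the estimate \eqref{eq:ball} gives $\mu(B^+)\gtrsim P^{-2-j}N^{-\eps/2}$. Thus $N^{3\eps/2}\lesssim P^5=N^{\eps/4}$, which is impossible.
\end{proof}

\section{The shifted convolution sum}\label{sec:sum}
We return to the setting of Theorem \ref{thm:A}, where we may assume $\eps\le1$ and $X$ large. In this section $o(1)$ refers to $X\to\infty$. Put $V=X^{\eps/16}$. There is $\delta_1\in(0,\eps/16]$, depending only on $\eps$ and $k_1$, such that
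\begin{equation}\label{eq:tail}
\int_{\{F_1>V\}}F_1^2\,d\mu\ll X^{-2\delta_1}\,.
\end{equation}
Indeed, let $N_1\le X$ be the level of $f_1$. As $F_1\ll N_1$, the integral vanishes unless $X\ll N_1^{16/\eps}$, and in that case Theorem \ref{thm:B} applies.

\subsection{A weighted sum}
For real $\xi$ define
\[
I(\xi)=\frac1X\sum_{n\ge1}\lambda_{f_1}(n+h)\overline{\lambda_{f_2}(n)}\,W\Big(\frac nX\Big)e\Big(\frac{n\xi}X\Big)\,,
\]
where $W(x)=(x+h/X)^{(k_1-1)/2}x^{(k_2-1)/2}e^{-2\pi(2x+h/X)}$. Trivially $I(\xi)\ll X^{o(1)}$.

\begin{prop}\label{prop:weighted}
Let $\eta=\delta_1/12$. Then $I(\xi)\ll X^{-\eta}$ for $|\xi|\le X^\eta$.
\end{prop}
\begin{proof}
Let $G=\mathrm{SL}_2(\RR)$ and $\Gamma=\Gamma_0(N)$. We use Iwasawa coordinates $g=\mathbf n(x)\mathbf a(y)\mathbf k(\theta)$, so that $gi=x+iy$, with Haar measure $dg=y^{-2}dx\,dy\,d\theta$. Then $\Gamma\backslash G$ has volume at most $NX^{o(1)}$. Let $j$ be the usual automorphy factor, and put
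\[
\phi_l(g)=j(g,i)^{-k_l}f_l(gi),\qquad\Psi(g)=\phi_1(g\mathbf n(\xi))\overline{\phi_2(g)}\,.
\]
Then $|\phi_l(g)|=F_l(gi)$, and $\Psi(\gamma g)=\chi(\gamma)\Psi(g)$ for $\gamma\in\Gamma$, where $\chi$ is a Dirichlet character modulo $N$ evaluated at the lower right entry.

Let $\omega=X^{-4\eta}$ and $U=\mathbf n(\ZZ)$. The region $|Xy-1|\le\omega$, $|\theta|\le\omega$ of $U\backslash G$ has volume $\Omega\asymp X\omega^2$. Let $\varphi(g)$ equal $e(-hx)/\Omega$ on this region and zero elsewhere. Unfolding gives
\begin{equation}\label{eq:poincare}
\int_{U\backslash G}\Psi\varphi\,dg=\int_{\Gamma\backslash G}\Psi K\,dg,\qquad K(g)=\sum_{\gamma\in U\backslash\Gamma}\chi(\gamma)\varphi(\gamma g)\,.
\end{equation}
On the support of $\varphi$ we have $g\mathbf n(\xi)i=x+(i+\xi+O(\omega^{1/2}))/X$ and $gi=x+(i+O(\omega))/X$. Both automorphy factors equal $X^{1/2}(1+O(\omega^{1/2}))$, and none of these error terms depends on $x$. Inserting the Fourier expansions and integrating over $x$, we find that the left-hand side of \eqref{eq:poincare} is
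\begin{equation}\label{eq:lhs}
e(h\xi/X)I(\xi)+O(\omega^{1/2}X^{o(1)})\,.
\end{equation}

We need two bounds for $K$. Let $z=gi$. A non-zero term of $K(g)$ corresponds to a primitive vector $cz+d$ of the lattice $\ZZ Nz+\ZZ$ with $|cz+d|^2\ll X\im z$. The lattice has covolume $N\im z$, so there are $O(1+X/N)$ such vectors. Hence
\begin{equation}\label{eq:Ksup}
K(g)\ll\frac1{N\omega^2}\,.
\end{equation}
Next, put $\mathbf w_c=\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$. An element of $\Gamma$ with $c\ne0$ equals $\mathbf n(a/c)\mathbf w_c\mathbf n(d/c)$, so a second unfolding gives
\[
\int_{\Gamma\backslash G}|K|^2dg\ll\frac1\Omega+\sum_{\substack{c\ne0\\N\mid c}}|S_\chi(-h,-h;c)|\int_G|\varphi(g)\varphi(\mathbf w_cg)|\,dg\,,
\]
where $S_\chi$ is the twisted Kloosterman sum. The last integrand vanishes unless $c^2(x^2+y^2)\ll1$. So $c\ll X$, and the integral is $O(1/(|c|\Omega))$.

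Write $|c|=c_1c_2$, where $c_1$ is composed of primes dividing $N$ and $(c_2,N)=1$. We estimate the factor modulo $c_1$ of the Kloosterman sum trivially and the factor modulo $c_2$ by Weil's bound, which gives
\[
|S_\chi(-h,-h;c)|\le c_1\tau(c_2)(h,c_2)^{1/2}c_2^{1/2}\,.
\]
Since $N\mid c_1$, we have $\sum_{c_1}c_1^{-1/2}\ll N^{-1/2}X^{o(1)}$. Therefore
\begin{equation}\label{eq:KL2}
\int_{\Gamma\backslash G}|K|^2dg\ll\frac{X^{o(1)}}{X\omega^2}\Big(\frac XN\Big)^{1/2}\,.
\end{equation}

Split the right-hand side of \eqref{eq:poincare} according to whether $|\phi_1(g\mathbf n(\xi))|\le V$. By Cauchy--Schwarz, \eqref{eq:KL2} and $\|F_2\|\ll X^{o(1)}$, the part where this holds is
\[
\ll X^{o(1)}V\omega^{-1}(N/X)^{1/4}\ll\omega^{-1}X^{-\eps/16+o(1)}\,,
\]
because $N/X\le X^{-\eps/2}$. On the other part we use \eqref{eq:Ksup}, Cauchy--Schwarz and the right invariance of $dg$. By \eqref{eq:tail} it is
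\[
\ll X^{o(1)}\omega^{-2}\Big(\int_{\{F_1>V\}}F_1^2\,d\mu\Big)^{1/2}\|F_2\|\ll\omega^{-2}X^{-\delta_1+o(1)}\,.
\]
Both bounds are at most $X^{-4\eta+o(1)}$, and comparison with \eqref{eq:lhs} completes the proof.
\end{proof}

\subsection{Removing the weight}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $X^{-1}\le\sigma<1/10$. Choose a smooth function $0\le W_0\le1$ supported on $[\sigma,1]$, equal to $1$ on $[2\sigma,1-\sigma]$, and with $W_0^{(j)}\ll\sigma^{-j}$. With $C=k_1+k_2+2$, two integrations by parts show that the Fourier transform of $W_0/W$ is $O(\sigma^{-C}(1+\xi^2)^{-1})$, uniformly for $1\le h\le X$. By the divisor bound and Fourier inversion,
\[
\frac{S(X,h)}X=\int_\RR\widehat{W_0/W}(\xi)\,I(\xi)\,d\xi+O(\sigma X^{o(1)})\,.
\]
We use Proposition \ref{prop:weighted} for $|\xi|\le X^\eta$ and the trivial bound otherwise. The right-hand side is then $\ll X^{o(1)}(\sigma^{-C}X^{-\eta}+\sigma)$. Taking $\sigma=X^{-\eta/(C+1)}$ proves the theorem for any $\delta<\eta/(C+1)$.
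\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:horo}]
Take $f_1=f_2=f$ and $X=1/y$. The positive measure $F(x+iy)^2dx$ on $\RR/\ZZ$ has total mass at most $X^{o(1)}$. For $1\le h\le X$ its $h$-th Fourier coefficient is $I(0)$, which is $O(X^{-\eta})$ by Proposition \ref{prop:weighted}. The Erd\H os--Tur\'an inequality now gives the corollary for any $\delta<\eta$.
\end{proof}

\end{document}
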